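\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{a4wide}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cM}{\mathcal M}
\newcommand{\cD}{\mathcal D}
\newcommand{\cP}{\mathcal P}
\newcommand{\cZ}{\mathcal Z}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\gr}{gr}

\title{Universality of Weierstrass Semigroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Hurwitz asked in 1893 which numerical semigroups occur as the Weierstrass semigroup of a point on a smooth curve. Given a system of polynomial equations with integer coefficients, we construct in polynomial time a numerical semigroup which occurs over an infinite field if and only if the system has a solution in that field. Moreover, the moduli space of pointed curves with this semigroup has the same singularities as the scheme of solutions. This is done by using towers of spectral covers and double covers to record, in a single semigroup, the vanishing sequences of many line bundles and of their products. As applications, we show that the problem of Hurwitz is polynomial-time equivalent to the solvability of polynomial systems, and in particular is NP-hard; we determine all the possible sets of characteristics in which a semigroup occurs; and we prove Murphy's law for the stratification of the moduli spaces of pointed curves by Weierstrass semigroups.
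\end{abstract}

\maketitle

\section{Introduction}

The Weierstrass semigroup is the basic discrete invariant of a point on an algebraic curve. The purpose of this paper is to show that the question of which semigroups occur contains every system of polynomial equations with integer coefficients. The rest of this introduction states the theorem and sets up the language of the proof. In Section~\ref{sec:covers} we show that a semigroup made of widely separated blocks forces the curve to cover a second curve, on which each block defines a line bundle. In Section~\ref{sec:packing} we use such covers to express by one semigroup any prescription of vanishing sequences for the products of two families of line bundles. In Section~\ref{sec:plane} we translate polynomial equations into prescriptions of this kind, by means of point configurations on plane curves, and prove the theorem. Section~\ref{sec:applications} contains the applications to fields of definition, singularities and complexity.

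\subsection{Weierstrass semigroups and the problem of Hurwitz}
A \emph{pointed curve} over a ring is a smooth projective curve $C$ with geometrically connected fibers, together with a section $P$. Over a field $k$, the pole orders at $P$ of the functions regular on $C\setminus P$ form the \emph{Weierstrass semigroup} of $(C,P)$. It is a numerical semigroup, that is, a submonoid of $\Z_{\geq0}$ with finite complement, and the number of its gaps is the genus $g$ of $C$. A numerical semigroup obtained in this way is called \emph{Weierstrass over $k$}.

The gaps are the integers $a+1$, where $a$ is the coefficient of $P$ in an effective canonical divisor. In the language of Amini~\cite{Am}, the largest such $a$ is the coefficient of $P$ in the $P$-reduced canonical divisor $K_P$. The behavior of this one coefficient is what gives the existence of Weierstrass points on tropical curves in~\cite{Am}. The problem of Hurwitz~\cite{Hu} asks for all the possibilities for the whole sequence on an algebraic curve. The extreme case $K_P=(2g-2)P$ is that of \emph{symmetric} semigroups, those for which there is an integer $F$ such that $n\in S$ if and only if $F-n\notin S$.

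Pinkham~\cite{Pi} rephrased the problem in terms of deformations of monomial curves. Eisenbud and Harris~\cite{EH} and Pflueger~\cite{Pf1} showed that large classes of semigroups of small weight, or small effective weight, do occur. Buchweitz~\cite{Bu} found the first semigroups which do not, and St\"ohr and Torres obtained others, including symmetric ones, from coverings~\cite{To1,To2}. Kaplan and Ye~\cite{KY} proved that the criteria of Buchweitz and of Eisenbud--Harris each settle only a set of semigroups of density zero. A recent account of obstructions is given by Stevens~\cite{St}.

Pointed curves with semigroup $S$ form a locally closed substack $\cM(S)$ of the moduli stack $\cM_{g,1}$ over $\Z$. We give it the usual determinantal structure: a family $q\colon C\to Y$ belongs to it if, for all $n\ge 0$, the sheaf $R^1q_*\cO(nP)$ is locally free of rank equal to the number of gaps larger than $n$. These stacks can be reducible~\cite{Pf2}. Our main result is the following.

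\begin{theorem}\label{thm:main}
There is an algorithm which, given finitely many polynomials with integer coefficients, defining an affine scheme $X$ over $\Z$, computes in polynomial time the list of gaps of a symmetric numerical semigroup $S$ with the following properties.
\begin{itemize}
\item[(i)] For every infinite field $k$, the semigroup $S$ is Weierstrass over $k$ if and only if $X(k)\neq\emptyset$.
\item[(ii)] Let $k$ be algebraically closed. For every $k$-point of one of $X$ and $\cM(S)$ there is a $k$-point of the other such that the two complete local rings become isomorphic after adjoining finitely many power series variables to each.
\end{itemize}
\end{theorem}

Here the complete local ring at a $k$-point is the hull~\cite{Sch} of its deformations, over $k$ in characteristic zero and over the Witt vectors of $k$ otherwise.

The theorem determines the complexity of the problem of Hurwitz over every infinite field (Theorem~\ref{thm:complexity}). In particular, unless $\mathrm{NP}=\mathrm{coNP}$, no system of obstructions which can be verified in polynomial time accounts for all the non-Weierstrass semigroups. It also produces semigroups which occur only in a given characteristic $p$, and semigroups which occur over $\mathbb C$ but not over $\mathbb R$. We are not aware of earlier examples of these phenomena.

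The models for Theorem~\ref{thm:main} are the universality theorem of Mn\"ev~\cite{Mn,LV} and the work of Vakil~\cite{Va}, who proved Murphy's law for, among other spaces, the moduli of curves with a linear system. On the tropical side, Cartwright~\cite{Ca} related the lifting of divisors of rank two from graphs to curves to the realization of matroids. In these results the equations are carried by an additional object, a linear system or a graph with a divisor, whereas here they have to be carried by the gap sequence of one point. The idea that a semigroup can force a covering, and the passage to symmetric semigroups by a double cover, are due to St\"ohr and Torres~\cite{To1,To2}. We combine them with the spectral curve construction~\cite{BNR}. Section~\ref{sec:staudt} is a version of the constructions of von Staudt on which Mn\"ev's theorem rests.

\subsection{Pointed curves and types of line bundles}
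Throughout the paper, $\Lambda$ is an Artin local ring. A reader interested only in part~(i) of Theorem~\ref{thm:main} may take $\Lambda$ to be a field and skip all the statements about lifting.

Let $I\subset\Z$ be non-empty and bounded below. A \emph{$\Lambda$-module of type $I$} is a free module with a basis $(v_i)_{i\in I}$, given up to triangular changes of basis. The \emph{order} $\nu(v)$ of $v=\sum\lambda_iv_i\neq0$ is the largest $i$ with $\lambda_i\neq0$, and $v$ is \emph{monic} if this $\lambda_i$ is a unit. Any family of monic elements, one of each order in $I$, is a basis. A submodule has \emph{type $I'\subset I$} if it is spanned by monic elements, one of each order in $I'$.

A bilinear map between such modules is \emph{strict} if it sends two monic elements of orders $i$ and $j$ to a monic element of order $i+j$. It is enough to check this on bases. An \emph{algebra of type $T$} is a commutative $\Lambda$-algebra $A$ which is a module of type $T$ and whose product is strict. An \emph{$A$-module of type $I$} is defined in the same way.

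Now let $(C,P)$ be a pointed curve over $\Lambda$ and $\cL$ a line bundle on $C$. We write $L=\Gamma(C\setminus P,\cL)$, and use the same convention for other letters. Expansion at $P$ embeds $L$ in $\Lambda((t))$. The order of a section is its pole order, and the section is monic if its leading coefficient is a unit. We say that $\cL$ has \emph{type $I$} if $L$ has a basis of monic sections, one of each order in $I$. Over a field every line bundle has a type, namely
\[
I=\{\,n\in\Z:\ h^0(\cL(nP))>h^0(\cL((n-1)P))\,\}.
\]
In general, $\cL$ has a type if and only if $H^1(\cL(nP))$ is free for all $n$. Indeed, this module is $\Lambda((t))/(L+t^{-n}\Lambda[[t]])$, which is free if $\cL$ has a type. Conversely, if these modules are free, then the $H^0(\cL(nP))$ are free and commute with base change, so a monic basis on the closed fiber lifts. The \emph{type of $(C,P)$} is that of $\cO_C$. Thus the objects of $\cM(S)$ over $\Lambda$ are the pointed curves of type $S$.

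The following dictionary is well known, see~\cite[\S13]{Pi}. We recall the argument.

\begin{lemma}\label{lem:dictionary}
Suppose that $T$ contains all large integers. Then $(C,P)\mapsto A=\Gamma(C\setminus P,\cO)$ is an equivalence between pointed curves of type $T$ and smooth algebras of type $T$. Moreover, $\cL\mapsto L$ is an equivalence between line bundles of type $I$ on $C$ and $A$-modules of type $I$.
\end{lemma}

\begin{proof}
Let $A$ be an algebra of type $T$ and $x\in A$ a monic element of order $m>0$. Every $A$-module $L$ of type $I$ is free of rank $m$ over $\Lambda[x]$. A basis consists of monic elements whose orders are the least elements of $I$ in the classes modulo $m$.

The Rees algebra $\bigoplus_nA_{\leq n}h^n$ is flat and finitely generated over $\Lambda$, and its $\Proj$ is a curve $C$ in which $\{h\neq0\}=\Spec A$. Inverting a homogeneous basis element of positive degree turns $\gr A$ into a ring $\Lambda[\tau^{\pm1}]$ with $\tau$ of degree one, and turns $\gr L$ into a free module of rank one. Hence $\{h=0\}$ is a section $P$. It is a Cartier divisor, with local equation $e/e'$ for monic $e,e'\in A$ with $\nu(e')=\nu(e)+1$. So $C$ is smooth along $P$, whether or not $A$ is smooth, and $\nu$ is the pole order. The geometric fiber of $C$ is integral because the product is strict.

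For the same reasons, the sheaf defined by the Rees module of $L$ is invertible along $P$, with pole order $\nu$. If $A$ is smooth, it is also invertible on $\Spec A$, because $L$ is flat over $\Lambda$ and its reduction to the residue field is torsion-free of rank one over a Dedekind domain. These constructions are inverse to those of the statement.
\end{proof}

For an integer $c\geq1$, we call a set $I\subset\Z$ \emph{$c$-bounded} if
\[
\Z_{\geq c}\subset I\subset\Z_{\geq-c}.
\]
We then define $\chi(I)$ by $\#\{i\in I: i\leq n\}=n+\chi(I)$ for large $n$, so that $|\chi(I)-1|\leq c$.

\begin{lemma}\label{lem:basic}
Let $(C,P)$ have type $T$, let $\cL$ and $\cL'$ have types $I$ and $I'$, and suppose that the three sets are $c$-bounded.
\begin{itemize}
\item[(a)] We have $\deg\cL=\chi(I)-\chi(T)$. In particular $|\deg\cL|\leq2c$ and $|\deg\cL-\deg\cL'|\leq2c$. If $I=T$, then $\cL$ is trivial.
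\item[(b)] The line bundle $\omega_{C/\Lambda}\otimes\cL^{-1}$ has type $\{n: 1-n\notin I\}$.
\item[(c)] Let $\cN$ be any line bundle of degree at least $3c$. Then $H^1(\cN)=0$, and every section of $\cN$ over a quotient of $\Lambda$ lifts to $\Lambda$. Over a field, the sections of $\cN$ realize all $1$-jets at every geometric point.
\end{itemize}
\end{lemma}

\begin{proof}
The formula in (a) is the Riemann--Roch theorem. If $I=T$, a monic section of order $0$ is a section of a bundle of degree $0$ which is non-zero on the closed fiber, so it vanishes nowhere. For (b), the cohomology modules of all the $\cL(nP)$ are free. By Serre duality, so are those of their Serre duals, and the type is then computed on the closed fiber. Part (c) follows from $3c\geq2g+1$.
\end{proof}

We will use the following remark repeatedly. The $A$-linear maps $L\to L'$ which raise orders by at most $n$ are the sections of $\cL^{-1}\otimes\cL'(nP)$. Such a map sends monic elements of order $i$ to monic elements of order $i+n$ exactly when the section does not vanish at $P$ on the closed fiber. In that case we say that it is a \emph{unit at $P$}.

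\subsection{Moduli problems and submersions}
By a \emph{moduli problem} $\mathcal X$ we mean a groupoid $\mathcal X(\Lambda)$ for each Artin local ring $\Lambda$, with base change functors. Schemes are examples. We write $\cM(T;I_1,\dots,I_n)$ for the problem of pointed curves of type $T$ equipped with line bundles of types $I_1,\dots,I_n$. The sets here are arbitrary $c$-bounded sets. If, for instance, $T$ is not a semigroup, the problem is empty.

\begin{definition}
A morphism $\Psi\colon\mathcal Y\to\mathcal X$ of moduli problems is a \emph{submersion} if it has the following two properties.
\begin{itemize}
\item \emph{Existence.} For every infinite field $k$, every object of $\mathcal X(k)$ is isomorphic to the image of an object of $\mathcal Y(k)$.
\item \emph{Lifting.} For every surjection $\Lambda\to\Lambda_0$, every $\eta_0\in\mathcal Y(\Lambda_0)$ and every lift $\xi$ of $\Psi(\eta_0)$ to $\Lambda$, there is a lift $\eta$ of $\eta_0$ such that $\Psi(\eta)$ and $\xi$ are isomorphic as lifts.
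\end{itemize}
\end{definition}

A composition of submersions is a submersion. If $U\subset X\times\mathbb A^n$ is an open subscheme which meets every fiber over the scheme $X$, then $U\to X$ is a submersion. The proof of Theorem~\ref{thm:main} consists in joining $\cM(S)$ to $X$ by submersions.

\section{Covers Determined by a Semigroup}\label{sec:covers}

Let $N\geq2$ and $c\geq1$. An \emph{$(N,c)$-block set} is a set of the form
\[
J=\bigcup_{j=0}^{N-1}(u_j+NI_j),
\]
where the \emph{blocks} $I_j$ are $c$-bounded, and the \emph{offsets} $u_j$ are pairwise distinct modulo $N$ and satisfy $u_0=0$ and $u_{j+1}-u_j\geq5Nc$. Here $NI=\{Ni:i\in I\}$. We write $J_{\leq j}=\bigcup_{i\leq j}(u_i+NI_i)$.

Throughout this section, $(C,P)$ is a pointed curve over $\Lambda$ whose type is an $(N,c)$-block set $S=\bigcup(w_j+NT_j)$. We put $T=T_0$ and $R=\Gamma(C\setminus P,\cO)$.

\subsection{The base curve and the pieces of a line bundle}

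\begin{proposition}\label{prop:blocks}
Let $V$ be an $R$-module whose type is an $(N,c)$-block set $J=\bigcup(u_j+NI_j)$.
\begin{itemize}
\item[(a)] There is a unique subalgebra $A\subset R$ of type $NT$. With the order $\nu/N$, it is the algebra of a pointed curve $(B,Q)$ of type $T$.
\item[(b)] For each $j$ there is a unique $A$-submodule $V_j\subset V$ of type $J_{\leq j}$. Put $V_{-1}=0$. Then $V_{j-1}\subset V_j$, and $L_j=V_j/V_{j-1}$, with the order $(\nu-u_j)/N$, is the module of a line bundle $\cL_j$ of type $I_j$ on $B$.
\item[(c)] There are $A$-linear splittings $L_j\to V_j$ which send monic elements of order $i$ to monic elements of order $u_j+Ni$.
\item[(d)] Let $R_j$ be the submodules given by (b) for $V=R$. If $u_j=w_j$, then $R_jV_0\subset V_j$.
\end{itemize}
\end{proposition}

We call $(B,Q)$ the \emph{base} of $(C,P)$, and $\cL_0,\dots,\cL_{N-1}$ the \emph{pieces} of $V$ or of the corresponding line bundle on $C$. By uniqueness, they commute with base change.

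\begin{proof}
Since $c\in T$, there is a monic $x\in R$ of order $Nc$. As in the proof of Lemma~\ref{lem:dictionary}, $V$ has a $\Lambda[x]$-basis of monic elements $v_a$ of order $a$, where $a$ runs over the least elements of $J$ in the classes modulo $Nc$. Those $a$ which lie in $J_{\leq j}$ satisfy $a<u_j+2Nc$. Let $V_j$ be the $\Lambda[x]$-span of the corresponding $v_a$. It has type $J_{\leq j}$. Every element of $J\setminus J_{\leq j}$ is at least $u_{j+1}-Nc\geq u_j+4Nc$. Therefore
\begin{equation}\label{eq:contains}
\text{a submodule of type $J_{\leq j}$ contains all elements of order less than $u_j+4Nc$.}
\end{equation}
Define in the same way a basis $(e_a)$ of $R$ and submodules $R_j$, and put $A=R_0$. If $e_a\in A$ and $v_b\in V_j$, then $\nu(e_av_b)<u_j+4Nc$, so $e_av_b\in V_j$ by~\eqref{eq:contains}. Thus $AV_j\subset V_j$. Taking $V=R$ and $j=0$ shows that $A$, which contains $1$ and $x$, is a subalgebra. The same estimate proves (d).

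By~\eqref{eq:contains}, any subalgebra of type $NT$ contains $x$ and the $e_a\in A$. So it contains $A$, and it equals $A$ because it has the same type. The uniqueness of $V_j$ follows in the same way.

We next check that $A$ is smooth. It is flat, so we may assume that $\Lambda=k$ is an algebraically closed field. An element of the fraction field $A\otimes_{k[x]}k(x)$ which is integral over $A$ belongs to the normal domain $R$. Its class in the free $k[x]$-module $R/A$ is torsion, hence zero. So $A$ is normal. The action of $A$ on $L_j$ is strict because its action on $V$ is. Lemma~\ref{lem:dictionary} now gives (a) and (b).

For (c), fix $j$ and filter each $V_i$, $i\leq j$, by the submodules $\{\nu\leq u_j+Nn\}$, $n\in\Z$. The Rees modules define coherent sheaves $\cV_0\subset\dots\subset\cV_j$ on $B$, with
\[
\cV_i/\cV_{i-1}=\cL_i(n_iQ),\qquad n_i=\lfloor(u_j-u_i)/N\rfloor .
\]
We have $n_j=0$, and $n_i\geq5c$ for $i<j$. By Lemma~\ref{lem:basic}, $\mathrm{Ext}^1(\cL_j,\cV_{j-1})=0$, so $\cV_j\to\cL_j$ has a section $\sigma$. It satisfies $\nu(\sigma v)\leq u_j+N\nu(v)$ when $\nu(v)$ is large, and hence for all $v\in L_j$, as we see by multiplying by a power of $x$. If $v$ is monic, then $\sigma v$ is monic of exactly this order, since it projects to $v$.
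\end{proof}

\subsection{Line bundles coming from the base}
The inclusion $A\subset R$ extends to Rees algebras and defines a finite morphism $\pi\colon C\to B$ with $\pi^*Q=NP$. The next statement shows that being a pull-back can be read from the type. This is how tensor products enter the construction.

\begin{proposition}\label{prop:pullback}
Let $\cL_0,\dots,\cL_{N-1}$ be the pieces of $\cO_C$. Let $J=\bigcup(w_j+NI_j)$ be an $(N,c)$-block set with the same offsets as $S$, and suppose that
\[
\chi(I_j)-\chi(I_0)=\chi(T_j)-\chi(T)\qquad\text{for all }j.
\]
Then $\pi^*$ is an equivalence from the groupoid of line bundles $\cE$ on $B$ such that $\cL_j\otimes\cE$ has type $I_j$ for all $j$, to the groupoid of line bundles of type $J$ on $C$. Its inverse takes a line bundle to its piece of index $0$.
\end{proposition}

\begin{proof}
Write $R=\bigoplus L_j$ as in Proposition~\ref{prop:blocks}(c). The module of $\pi^*\cE$ is $R\otimes_AE=\bigoplus L_j\otimes_AE$. Multiplication by a monic element of $E^{-1}$ maps this module into $R$ and each summand into $L_j$. It shifts orders by a constant and multiplies leading coefficients by a unit. It follows that a monic element of order $i$ of $L_j\otimes E$ is monic of order $w_j+Ni$ as a section of $\pi^*\cE$. So if the $\cL_j\otimes\cE$ have types $I_j$, then $\pi^*\cE$ has type $J$, and its piece of index $0$ is $\cE$.

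Conversely, let $\cV$ have type $J$ and pieces $\cW_0,\dots,\cW_{N-1}$, and put $\cE=\cW_0$. By Proposition~\ref{prop:blocks}(d), multiplication induces a strict $A$-bilinear map $L_j\times E\to W_j$. This is a morphism $\cL_j\otimes\cE\to\cW_j$ which is a unit at $Q$. By the hypothesis on $\chi$, the two bundles have the same degree, so the morphism is an isomorphism. Thus $\cL_j\otimes\cE$ has type $I_j$. Moreover, $R\otimes_AE\to V$ is an isomorphism, because it is one on the successive quotients. It sends $1\otimes e$, for $e\in E$ monic, to a monic element of the same order, so it extends to an isomorphism $\pi^*\cE\simeq\cV$.
\end{proof}

\section{Packing Line Bundles into a Semigroup}\label{sec:packing}

Let $n,r\geq2$, and let $I_{ij}$, for $0\leq i\leq n$ and $0\leq j\leq r$, be $c$-bounded sets. Put $T=I_{00}$ and assume that
\begin{equation}\label{eq:chi}
\chi(I_{ij})+\chi(T)=\chi(I_{i0})+\chi(I_{0j})\qquad\text{for all }i,j.
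\end{equation}
Let $\cD$ be the moduli problem of pointed curves $(B,Q)$ with line bundles $\cL_1,\dots,\cL_n$ and $\cE_1,\dots,\cE_r$ such that, with $\cL_0=\cE_0=\cO_B$,
\[
\cL_i\otimes\cE_j\ \text{ has type }\ I_{ij}\qquad\text{for all }i,j.
\]
This section is devoted to the following theorem.

\begin{theorem}\label{thm:packing}
There are a $13^4n^2r^2c$-bounded set $S$, computable from the $I_{ij}$ in time polynomial in $n$, $r$ and $c$, and a submersion $\cM(S)\to\cD$.
\end{theorem}

We use two kinds of covers. A spectral cover replaces several line bundles by one, and a double cover absorbs one line bundle into the semigroup.

\subsection{Spectral covers}

\begin{proposition}\label{prop:spectral}
Let $N\geq2$, and let $T,I_0,\dots,I_{N-1}$ be $c$-bounded. Put $w=13Nc+1$, $u=8Nc+1$, and
\[
T'=\bigcup_{j=0}^{N-1}(jw+NT),\qquad J=\bigcup_{j=0}^{N-1}(ju+NI_j).
\]
Taking the base and the pieces defines a submersion $\cM(T';J)\to\cM(T;I_0,\dots,I_{N-1})$.
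\end{proposition}

\begin{proof}
Both $T'$ and $J$ are $(N,c)$-block sets, so the morphism is defined. We first describe the objects lying over a given $(B,Q,\cL_0,\dots,\cL_{N-1})$. Let $A$ be the algebra of $B$. Make $V=\bigoplus L_j$ a $\Lambda$-module of type $J$, by giving the order $ju+Ni$ to a monic element of order $i$ of $L_j$.

Call an $A$-linear endomorphism $\varphi$ of $V$ \emph{admissible} if it sends monic elements to monic elements and raises their order by $w$. Let $\varphi_{ij}\colon L_j\to L_i$ be its entries, and put
\[
n_{ij}=\Bigl\lfloor\frac{w+(j-i)u}{N}\Bigr\rfloor,\qquad \cN_{ij}=\cL_j^{-1}\otimes\cL_i(n_{ij}Q).
\]
The fraction is an integer exactly when $i\equiv j+1\pmod N$. Hence $\varphi$ is admissible if and only if every $\varphi_{ij}$ is a section of $\cN_{ij}$, and the $N$ entries with $i\equiv j+1$ are units at $Q$. If $i\leq j+1$, then $n_{ij}\geq5c$ and $\deg\cN_{ij}\geq3c$. If $i\geq j+2$, then $n_{ij}<-3c$, so $\cN_{ij}$ has negative degree and $\varphi_{ij}=0$.

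Let $\varphi$ be admissible, and let $(e_s)_{s\in T}$ be a monic basis of $A$. The operator $e_s\varphi^j$ preserves monic elements and raises orders by $Ns+jw$. For $0\leq j<N$ these integers are distinct, so the operators are linearly independent. By the Cayley--Hamilton theorem they form a basis of
\[
A[\varphi]\simeq A[Y]/(\det(Y-\varphi)).
\]
With respect to this basis, the order of an element of $A[\varphi]$, and whether it is monic, can be read from its value on a monic element of $V$. It follows that $A[\varphi]$ is an algebra of type $T'$ and that $V$ is an $A[\varphi]$-module of type $J$. If $A[\varphi]$ is smooth, we obtain an object of $\cM(T';J)$. By the uniqueness in Proposition~\ref{prop:blocks}, its base is $(B,Q)$ and its pieces are the $\cL_j$.

Every object $(A',V)$ of $\cM(T';J)$ has this form. Indeed, split $V$ by Proposition~\ref{prop:blocks}(c), and let $\varphi$ be the action of a monic $y\in A'$ of order $w$. Then $\varphi$ is admissible, and $A'=A[\varphi]$ because the $e_sy^j$ with $j<N$ form a basis of $A'$.

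\smallskip
\emph{Lifting.} Describe an object over $\Lambda_0$ by an admissible matrix. Given a lift of $(B,Q,\cL_j)$ to $\Lambda$, lift the entries with $i\leq j+1$ by Lemma~\ref{lem:basic}(c), and the other entries by zero. The lifted matrix is admissible. Its algebra is flat with smooth closed fiber, hence smooth.

\smallskip
\emph{Existence.} Let $\Lambda=k$ be an infinite field. Take distinct constants $\alpha_j\in k$ on the diagonal, sections $s_j=\varphi_{j,j-1}$ which are units at $Q$ just below the diagonal, a general section $f=\varphi_{0,N-1}$ in the corner, and zero elsewhere. This matrix is admissible. With $h(Y)=\prod(Y-\alpha_j)$ and $s=s_1\cdots s_{N-1}$, we have
\[
\det(Y-\varphi)=h(Y)-fs .
\]
At a singular geometric point $(p,Y_0)$ of this curve, $h'(Y_0)=0$, $(fs)(p)=h(Y_0)$ and $d(fs)(p)=0$. Since $h$ has simple roots, there are finitely many possible $Y_0$, and $h(Y_0)\neq0$. Thus $s(p)\neq0$, and the two other equations prescribe the $1$-jet of $f$ at $p$. By Lemma~\ref{lem:basic}(c) these are two independent conditions on $f$, while $p$ varies in a curve. So $A[\varphi]$ is smooth for general $f$.
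\end{proof}

\subsection{Double covers}
The following construction is classical over a field, see~\cite{To1}. We need it over Artin rings and in all characteristics.

\begin{proposition}\label{prop:double}
Let $T$ and $I$ be $c$-bounded, and put $w=10c+1$ and $S=2T\cup(w+2I)$. Taking the base and the piece of index $1$ of the structure sheaf defines a submersion $\cM(S)\to\cM(T;I)$.
\end{proposition}

\begin{proof}
The set $S$ is a $(2,c)$-block set. By Proposition~\ref{prop:blocks}(c), an object over $(B,Q,\cL)$ is an $A$-algebra $R=A\oplus Lz$, where $z$ is a formal symbol and $\nu(vz)=w+2\nu(v)$. Since $L$ is invertible, the $A$-algebra structures on $A\oplus Lz$ with unit $1\in A$ are given by
\[
(vz)(v'z)=b(v\otimes v')+a(v)v'z,
\]
with arbitrary $A$-linear maps $a\colon L\to A$ and $b\colon L^{\otimes2}\to A$. Locally $R=A[z]/(z^2-az-b)$. The product is strict if and only if $a$ is a section of $\cL^{-1}(5cQ)$, and $b$ is a section of $\cL^{-2}(wQ)$ which is a unit at $Q$. Both bundles have degree at least $3c$. So $a$ and $b$ can always be lifted, which gives the lifting property.

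Over an infinite field, fix $a\neq0$. A singular geometric point $(p,z)$ satisfies $2z=a(p)$. In every characteristic, this equation defines a locus of dimension at most one in the total space of $\cL^{-1}$. At a point of this locus, the remaining conditions $b(p)=z^2-a(p)z$ and $db(p)=-z\,da(p)$ prescribe the $1$-jet of $b$. Hence $R$ is smooth for general $b$.
\end{proof}

\subsection{Products of line bundles}
We first combine the two covers.

\begin{corollary}\label{cor:pack}
Let $n\geq2$ and $c\geq1$. There are explicit offsets $w_0,\dots,w_{2n-1}$ for $(2n,c)$-block sets with the following properties. Every $(2n,c)$-block set with these offsets is $13^2n^2c$-bounded. If $S$ is the one with blocks
\[
(\underbrace{T,\dots,T}_{n},I_1,\dots,I_n),
\]
then the first $n$ pieces of the structure sheaf of a curve of type $S$ are trivial, and the base and the last $n$ pieces define a submersion $\cM(S)\to\cM(T;I_1,\dots,I_n)$.
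\end{corollary}

\begin{proof}
Apply Proposition~\ref{prop:spectral} with $N=n$. The sets $T'$ and $J$ are $c'$-bounded for $c'=13n^2c$. Apply Proposition~\ref{prop:double} to them, with $w'=10c'+1$. We obtain a submersion from $\cM(S)$, where $S=2T'\cup(w'+2J)$. This set has the stated blocks, and offsets
\[
w_j=2jw,\qquad w_{n+j}=w'+2ju\qquad(0\leq j<n).
\]
These are distinct modulo $2n$, consecutive ones differ by at least $10nc$, and $w_{2n-1}+2nc\leq13^2n^2c$. By the uniqueness in Proposition~\ref{prop:blocks}, the curve and the line bundles obtained in two steps are the base and the last $n$ pieces for this block decomposition. The first $n$ pieces have type $T$, so they are trivial by Lemma~\ref{lem:basic}(a).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:packing}]
For $0\leq j\leq r$, let $J_j$ be the set with the offsets of Corollary~\ref{cor:pack} and with blocks
\[
(\underbrace{I_{0j},\dots,I_{0j}}_{n},I_{1j},\dots,I_{nj}).
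\]
The corollary gives a submersion
\begin{equation}\label{eq:first}
\cM(J_0)\to\cM(T;I_{10},\dots,I_{n0}),\qquad (C,P)\mapsto(B,Q,\cL_1,\dots,\cL_n).
\end{equation}
By~\eqref{eq:chi} and Proposition~\ref{prop:pullback}, a line bundle of type $J_j$ on $C$ is the same thing as a line bundle $\cE_j$ on $B$ such that $\cL_i\otimes\cE_j$ has type $I_{ij}$ for $0\leq i\leq n$. Therefore $\cM(J_0;J_1,\dots,J_r)$ is the fiber product of $\cM(J_0)$ and $\cD$ over the target of~\eqref{eq:first}. The existence and lifting properties are preserved by base change, so
\[
\cM(J_0;J_1,\dots,J_r)\to\cD
\]
is a submersion. The sets $J_j$ are $13^2n^2c$-bounded. A second application of Corollary~\ref{cor:pack} gives a $13^4n^2r^2c$-bounded set $S$ and a submersion $\cM(S)\to\cM(J_0;J_1,\dots,J_r)$. All the sets are given by explicit formulas, and the theorem follows.
\end{proof}

\section{Point Configurations on Plane Curves}\label{sec:plane}

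We now look for sets $I_{ij}$ such that $\cD$ reflects a given scheme. The line bundles will be attached to finitely many points of a plane curve, and their types will express conditions of the following kind.

\begin{definition}\label{def:pattern}
A \emph{pattern} on $\{1,\dots,n\}$ is a family $\cZ$ of subsets of size at most three, which contains the singletons and is closed under taking subsets. Each pair in $\cZ$ is labelled \emph{vertical} or \emph{slanted}, and each triple is labelled \emph{collinear} or \emph{non-collinear}. The pairs contained in a triple are all slanted.

A \emph{realization} over $\Lambda$ is a family of points $p_i=(x_i,y_i)\in\Lambda^2$, with distinct reductions to the residue field, such that:
\begin{itemize}
\item $x_i-x_j$ is zero for a vertical pair and a unit for a slanted pair;
\item the determinant with rows $(1,x_i,y_i)$ is zero for a collinear triple and a unit for a non-collinear triple.
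\end{itemize}
The realizations are the points of a locally closed subscheme $Y_\cZ\subset\mathbb A^{2n}_\Z$.
\end{definition}

\subsection{From equations to patterns}\label{sec:staudt}

\begin{proposition}\label{prop:staudt}
From the equations of an affine scheme $X$ over $\Z$, one can compute in polynomial time a pattern $\cZ$ on at least three points which admits a submersion $Y_\cZ\to X$.
\end{proposition}

\begin{proof}
After adding variables for the intermediate results in the evaluation of the polynomials, we may assume that each equation is $a+b=z$ or $ab=z$, where the letters stand for variables or for the constants $0$ and $1$.

We make these equations non-degenerate in two steps. First, replace each equation $ab=z$ by the equations
\[
a+\alpha=a',\quad b+\alpha=b',\quad a+b'=z',\quad a'b'=u,\quad \alpha z'=v,\quad z+v=u
\]
in six new variables, which are required to be units. Since $a'b'-\alpha z'=ab$, this adds one free parameter $\alpha$, for which finitely many values are excluded in each fiber. Every equation now reads $a*b=z*e$, where $(*,e)$ is $(+,0)$ or $(\cdot,1)$, and in the second case all the terms are units. Second, replace each such equation by
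\[
a*b=s*t,\qquad z*e=s*t,
\]
with new variables $s,t$. We require that $s$ and $t$ differ from $a,b,z,e$ by units and, in the multiplicative case, that they are units. Again this adds one free parameter with finitely many excluded values. We obtain a submersion $X'\to X$, where $X'$ is defined by conditions of two kinds:
\begin{itemize}
\item[(A)] $a_1+b_1=a_2+b_2$, where each of $a_1,b_1$ differs from each of $a_2,b_2$ by a unit;
\item[(M)] $a_1b_1=a_2b_2$, with the same requirement, and where the four terms are units.
\end{itemize}

Say that three pairs $(a_i,b_i)$ of points of $\mathbb P^1(\Lambda)$ are \emph{in involution} if points from different pairs have distinct reductions and
\begin{equation}\label{eq:involution}
[b_3a_1]\,[b_1a_2]\,[b_2a_3]=[b_3a_2]\,[b_1a_3]\,[b_2a_1],
\end{equation}
where the brackets are determinants of homogeneous coordinates. This property is invariant under $\mathrm{PGL}_2$. It is (A) when $(a_3,b_3)=(\infty,\infty)$, and it is (M) when $(a_3,b_3)=(0,\infty)$.

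Call \emph{symbols} the variables of $X'$ together with $0,1,\infty$. Each condition (A) or (M) gives a sextuple of symbols. Let $X''$ be the scheme of assignments of a value $\xi_\sigma\in\mathbb A^1$ to each symbol $\sigma$, such that $\xi_0-\xi_1$ and all $\xi_\sigma-\xi_\infty$ with $\sigma\neq\infty$ are units, and all the sextuples are in involution. The projective transformation which takes $(0,1,\infty)$ to $(\xi_0,\xi_1,\xi_\infty)$ identifies $X''$ with an open subscheme of $X'\times\mathrm{PGL}_2$ meeting every fiber. Since $\mathrm{PGL}_2$ is smooth and its points over an infinite field are dense, $X''\to X'$ is a submersion.

We now define the pattern. It has one point $q_\sigma$ for each symbol, and the pairs $\{q_0,q_1\}$ and $\{q_\sigma,q_\infty\}$ are slanted. For each sextuple it has six more points $\mathbf a_i,\mathbf b_i$, each of which forms a vertical pair with the point $q_\sigma$ of its symbol. The triples
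\[
\mathbf a_1\mathbf a_2\mathbf a_3,\qquad \mathbf a_1\mathbf b_2\mathbf b_3,\qquad \mathbf a_2\mathbf b_3\mathbf b_1,\qquad \mathbf a_3\mathbf b_1\mathbf b_2
\]
are collinear, the twelve pairs they contain are slanted, and $\mathbf a_1\mathbf a_2\mathbf b_3$ is non-collinear.

Let $a_i,b_i$ be the abscissas of these six points. The four lines have equations $y=\ell(x)$ and $y=\ell(x)+\lambda_i(x-a_i)$ for $i=1,2,3$, where $\ell$ is an affine function. The conditions on the triples say that $\lambda_1$ is a unit and that
\[
\lambda_1(b_3-a_1)=\lambda_2(b_3-a_2),\quad \lambda_2(b_1-a_2)=\lambda_3(b_1-a_3),\quad \lambda_3(b_2-a_3)=\lambda_1(b_2-a_1).
\]
The first two equations determine $\lambda_2$ and $\lambda_3$, and the third then becomes~\eqref{eq:involution}. Thus a realization consists of a point of $X''$, the ordinates of the $q_\sigma$, and a pair $(\ell,\lambda_1)$ for each sextuple, subject only to the conditions that each $\lambda_1$ is a unit and that all the points are distinct.

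The six points of one sextuple are automatically distinct, because $\mathbf b_i$ is not on the line $y=\ell(x)$. The remaining coincidences are avoided by translating each sextuple and each $q_\sigma$ vertically by a general amount. So $Y_\cZ$ is an open subscheme of an affine space over $X''$ which meets every fiber, and $Y_\cZ\to X''$ is a submersion.
\end{proof}

\subsection{From patterns to line bundles}
Let $\cZ$ be a pattern on $n\geq3$ points. Put $d=2n+2$, and let $T$ be the semigroup generated by $d$ and $d+1$. It is symmetric, and its largest gap is $F=d^2-d-1>2d$. For $Z\in\cZ$ we define a set $\Delta(Z)\subset T$ with $|Z|$ elements. It is $\emptyset$ for $Z=\emptyset$, it is $\{0\}$ for a singleton, and otherwise it is given by the table
\[
\begin{array}{c|cccc}
Z&\text{slanted}&\text{vertical}&\text{collinear}&\text{non-collinear}\\ \hline
\Delta(Z)&\{0,d\}&\{0,d+1\}&\{0,d,2d\}&\{0,d,d+1\}
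\end{array}
\]
For $Z\in\cZ$ and $1\leq i\leq n$, put
\[
I_{0,Z}=T\setminus\Delta(Z),\qquad
I_{i,Z}=\begin{cases}T\setminus\Delta(Z\setminus\{i\})&\text{if }i\in Z,\\ (T\setminus\Delta(Z))\cup\{F\}&\text{if }i\notin Z.\end{cases}
\]
These sets are $d^2$-bounded and satisfy~\eqref{eq:chi}, with $Z=\emptyset$ in the role of the index $j=0$. Let $\cD_\cZ$ be the corresponding moduli problem of Section~\ref{sec:packing}. We write its objects as $(B,Q,\cL_i,\cE_Z)$.

Let $A$ be an algebra of type $T$, and let $x,y\in A$ be monic of orders $d$ and $d+1$. The monomials $x^ay^b$ with $b<d$ form a basis of $A$, so $A=\Lambda[x,y]/(G)$ with
\begin{equation}\label{eq:plane}
G=y^d-\lambda x^{d+1}+\sum_{da+(d+1)b<d(d+1)}\lambda_{ab}\,x^ay^b,\qquad\lambda\in\Lambda^\times .
\end{equation}
Conversely, every such $G$ defines an algebra of type $T$. Let $\cP$ be the scheme of pairs formed by a realization $(p_i)$ of $\cZ$ and a polynomial~\eqref{eq:plane} which defines a smooth affine curve through all the $p_i$. We write $p_Z=\sum_{i\in Z}p_i$.

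\begin{proposition}\label{prop:plane}
The projection $\cP\to Y_\cZ$ is a submersion. The line bundles $\cL_i=\cO(p_i)$ and $\cE_Z=\cO(-p_Z)$ define a morphism $\cP\to\cD_\cZ$, which is also a submersion.
\end{proposition}

We first compute the types involved.

\begin{lemma}\label{lem:plane}
Let $(B,Q)$ have type $T$, let $x,y$ be as above, and let $p_1,\dots,p_n$ be disjoint sections of $B\setminus Q$.
\begin{itemize}
\item[(a)] If $\cL$ has type $I$, then $\cL^{-1}$ has type $\{s:F-s\notin I\}$. In particular, if $\cL$ has type $T\setminus\Delta(Z)$, then $\cL^{-1}$ has type $T\cup(F-\Delta(Z))$, whose least element is $0$.
\item[(b)] The $p_i$ realize $\cZ$ if and only if $\cO(-p_Z)$ has type $I_{0,Z}$ for all $Z\in\cZ$.
\item[(c)] In that case, $\cO(p_i-p_Z)$ has type $I_{i,Z}$ for all $i\geq1$ and all $Z\in\cZ$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) The form $dx/G_y=-dy/G_x$ generates $\omega_{B/\Lambda}$ on $B\setminus Q$. One of $d$ and $d+1$ is a unit in $\Lambda$. The corresponding expression shows that this form is monic with a zero of order $(d+1)(d-2)=F-1$ at $Q$. So $\omega_{B/\Lambda}\simeq\cO((F-1)Q)$, and we apply Lemma~\ref{lem:basic}(b).

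(b) The module of $\cO(-p_Z)$ is the kernel of the surjection $A\to\Lambda^Z$ given by evaluation. It has type $T\setminus\Delta(Z)$ if and only if the monomials with orders in $\Delta(Z)$ map to a basis of $\Lambda^Z$, and every other basis monomial maps to a combination of those among them which have smaller order. The first four basis monomials are $1,x,y,x^2$. For a singleton there is no condition. For $\{1,x\}$ the condition is that $x_i-x_j$ is a unit. For $\{1,y\}$ it is that $x_i=x_j$, since $y_i-y_j$ is then a unit. For $\{1,x,x^2\}$ it is that the abscissas differ by units and $y$ is an affine function of $x$ on the three points. For $\{1,x,y\}$ it is that the determinant is a unit. These are the conditions of Definition~\ref{def:pattern}.

(c) For $i\in Z$ this is (b). Let $i\notin Z$. By (a) and (b), $\cO(p_i)$ has type $T\cup\{F\}$, so its module is $A\oplus\Lambda f$ with $f$ monic of order $F$. Subtracting a combination of the monomials with orders in $\Delta(Z)$, we can make $f$ vanish on $p_Z$. Since $F>2d$, it remains monic of order $F$. The module of $\cO(p_i-p_Z)$ is then the direct sum of $\Lambda f$ and the module of $\cO(-p_Z)$.
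\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:plane}]
All polynomials of degree at most $d-1=2n+1$ are allowed as lower terms in~\eqref{eq:plane}. Over an algebraically closed field they realize arbitrary $1$-jets at any $n+1$ distinct points of the plane, as one sees by multiplying affine functions by the squares of $n$ affine functions.

Fix a realization over an infinite field. The $G$ with $\lambda=1$ which vanish at the $p_i$ form a non-empty affine space. In this space, a singularity at one of the $p_i$ imposes two conditions, and a singularity at another given point of the plane imposes three. So a general member is smooth. For the lifting property, lift $G$ arbitrarily. Evaluation of the lower terms at the lifted points is surjective by Nakayama's lemma, so the lift can be corrected to vanish at these points. Thus $\cP\to Y_\cZ$ is a submersion.

The morphism $\cP\to\cD_\cZ$ is defined by Lemma~\ref{lem:plane}. Let $(B,Q,\cL_i,\cE_Z)$ be any object of $\cD_\cZ(\Lambda)$. The bundle $\cL_i$ has degree one, and its type has least element $0$. So $H^0(\cL_i)$ is generated by one section, which is a unit at $Q$, and $\cL_i\simeq\cO(p_i)$ for a unique section $p_i$ of $B\setminus Q$. Likewise, by Lemma~\ref{lem:plane}(a), $H^0(\cE_Z^{-1})$ is generated by a section which is a unit at $Q$. Let $D_Z$ be its divisor, which has degree $|Z|$.

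If $i\in Z$, then $\cE_Z^{-1}(-p_i)=(\cL_i\otimes\cE_Z)^{-1}$ also has a section which is a unit at $Q$, again by Lemma~\ref{lem:plane}(a). This section generates $H^0(\cE_Z^{-1})$, so $D_Z\geq p_i$. In particular $\cE_{\{j\}}\simeq\cO(-p_j)$. For $i\neq j$ we have $0\notin I_{i,\{j\}}$, so $\cO(p_i-p_j)$ is non-trivial on the closed fiber, and $p_i$ and $p_j$ are disjoint. Hence $D_Z\geq p_Z$, and equality holds by degree. By Lemma~\ref{lem:plane}(b), the $p_i$ realize $\cZ$ for every choice of $x$ and $y$.

We have shown that every object of $\cD_\cZ(\Lambda)$ comes from $\cP(\Lambda)$, the only choices being those of $x$, $y$ and of the isomorphisms of line bundles. Monic elements lift to monic elements of the same order, and the isomorphisms are unique up to $\Lambda^\times$. So all these choices lift along a surjection $\Lambda\to\Lambda_0$, and $\cP\to\cD_\cZ$ is a submersion.
\end{proof}

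\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Compute the pattern $\cZ$ of Proposition~\ref{prop:staudt}, the sets $I_{i,Z}$, and the set $S_0$ which Theorem~\ref{thm:packing} attaches to them. This takes polynomial time. We have submersions
\begin{equation}\label{eq:chain}
\cM(S_0)\longrightarrow\cD_\cZ\longleftarrow\cP\longrightarrow X .
\end{equation}
By the existence property, for an infinite field $k$ the four problems have $k$-points simultaneously. This proves (i) for $S_0$.

Let $k$ be algebraically closed. Every $k$-point at one end of~\eqref{eq:chain} extends to a compatible family of $k$-points of the four problems. The problem $\cD_\cZ$ is an algebraic stack, locally closed in a fibered power of the Picard stack of the universal pointed curve, so the deformations of its point have a hull $H$. By the lifting property, the complete local rings of $\cM(S_0)$ and of $\cP$ are versal deformation rings for this point. Hence both are power series rings over $H$. In the same way, the complete local ring of $\cP$ is a power series ring over that of $X$. This proves (ii) for $S_0$.

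The algorithm now tests whether $S_0$ is a numerical semigroup. If it is not, then $\cM(S_0)$ is empty, and so is $X$. In that case we replace $S_0$ by the semigroup of Buchweitz, with gaps $1,\dots,12,19,21,24,25$. It is not Weierstrass over any field: there are $46$ sums of two gaps, which would give $46$ independent quadratic differentials on a curve of genus $16$. So in all cases we have a numerical semigroup $S_0$ satisfying (i) and (ii).

It remains to make it symmetric. Let $K=\{s:1-s\notin S_0\}$. If $S_0$ has genus $g$, then $S_0$ and $K$ are $c$-bounded for $c=2g+2$. By Lemma~\ref{lem:basic}(a) and (b), a line bundle on a curve of type $S_0$ has type $K$ if and only if it is isomorphic to the canonical bundle. So $\cM(S_0;K)\to\cM(S_0)$ is a submersion. Put
\[
S=2S_0\cup(w+2K),\qquad w=10c+1 .
\]
This is a numerical semigroup, because $K+S_0\subset K$ and $w+K+K\subset S_0$. It is symmetric, because $2s\in S$ if and only if $w+2-2s\notin S$. Proposition~\ref{prop:double} gives a submersion $\cM(S)\to\cM(S_0)$, so $S$ satisfies (i) and (ii).
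\end{proof}

\section{Applications: Ground Fields, Singularities and Complexity}\label{sec:applications}

\subsection{Dependence on the ground field}
The \emph{characteristic set} of a numerical semigroup is the set of characteristics of the algebraically closed fields over which it is Weierstrass.

\begin{corollary}
A subset of $\{0,2,3,5,\dots\}$ is the characteristic set of a numerical semigroup if and only if it is a finite set of primes or the complement of a finite set of primes.
\end{corollary}

\begin{proof}
The characteristic set of $S$ is the image of $\cM(S)$ in $\Spec\Z$. It is constructible by Chevalley's theorem, so it has one of the two forms. Conversely, let $q$ be the product of a finite set of primes, and apply Theorem~\ref{thm:main} to $\Spec\Z/q\Z$ and to $\Spec\Z[1/q]$.
\end{proof}

In particular, for each prime $p$ there is a pointed curve in characteristic $p$ whose gap sequence occurs on no Riemann surface.

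\begin{corollary}
For every number field $k_0$ there is a numerical semigroup which is Weierstrass over a field $k$ of characteristic zero if and only if $k_0$ embeds in $k$. In particular, some semigroups are Weierstrass over $\mathbb C$ but not over $\mathbb R$, and some are Weierstrass over $\mathbb R$ but not over $\mathbb Q$.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:main} to the minimal polynomial of an algebraic integer which generates $k_0$.
\end{proof}

\subsection{Singularities of Weierstrass loci}
Part (ii) of Theorem~\ref{thm:main} is Murphy's law in the sense of~\cite{Va}.

\begin{corollary}
Up to smooth factors, every singularity of finite type over $\Z$ appears on $\cM(S)$ for some symmetric numerical semigroup $S$.
\end{corollary}

The theorem also controls all the points of $\cM(S)$ at once. For example, $X=\Spec\Z[t]/(t^2)$ gives a semigroup whose locus in the moduli space of complex pointed curves is non-empty and nowhere reduced.

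\subsection{The complexity of the problem of Hurwitz}
We fix an infinite field $k$, and represent a numerical semigroup by the list of its gaps.

\begin{theorem}\label{thm:complexity}
The following two problems reduce to each other in polynomial time:
\begin{itemize}
\item decide whether a numerical semigroup is Weierstrass over $k$;
\item decide whether a system of polynomial equations with integer coefficients has a solution in $k$.
\end{itemize}
In particular, the first problem is NP-hard, already for symmetric semigroups. For $k=\mathbb R$ it is complete for the existential theory of the reals, and for $k=\mathbb Q$ it is equivalent to Hilbert's tenth problem over $\mathbb Q$.
\end{theorem}

\begin{proof}
Theorem~\ref{thm:main} reduces the second problem to the first. The second is NP-hard, since Boolean variables are expressed by $t^2=t$ and clauses by the vanishing of products.

For the opposite reduction, let $S$ have genus $g$, let $m\leq g+1$ be its least positive element, and let $a_i$ be the least element of $S$ congruent to $i$ modulo $m$. An algebra $A$ of type $S$ over $k$ is a free $k[x]$-module with basis $e_0=1,e_1,\dots,e_{m-1}$ and a commutative associative product
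\[
e_ie_j=\sum_l c_{ij}^l(x)\,e_l,\qquad m\deg c_{ij}^l+a_l\leq a_i+a_j,
\]
with equality when $l\equiv i+j\pmod m$. These requirements form a system of polynomial size in the coefficients of the $c_{ij}^l$ and the inverses of the relevant leading coefficients.

By Lemma~\ref{lem:dictionary}, it remains to express that $A$ is smooth. The proof of that lemma shows that $\Spec A$ is geometrically integral and generically smooth. So it is smooth if and only if $\Omega_{A/k}$ is projective. This module is the cokernel of the Jacobian matrix $\Theta$ of the relations above. It is projective if and only if $\Theta\,\Xi\,\Theta=\Theta$ for some matrix $\Xi$ over $A$.

This is a linear system over $k[x]$, whose size and whose degrees are polynomial in $g$. Suppose that it is solvable, that it has rank $\rho$, and that its entries have degree at most $D$. Choose a non-zero minor $\delta$ of size $\rho$. Using the homogeneous solutions given by Cramer's rule, we can reduce modulo $\delta$ the unknowns outside this minor. Cramer's rule then bounds the degrees of all the unknowns by $2\rho D$. So the existence of $\Xi$ is expressed by polynomially many further unknowns and equations.
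\end{proof}

\begin{remark}
The semigroups we construct are large and very special: a pattern with $n$ points and $O(n)$ conditions gives genus $O(n^6)$, with a large constant. We do not know the least genus, or the least multiplicity, for which being Weierstrass depends on the characteristic. Over a finite field $k$, the proof still shows that $X(k)\neq\emptyset$ whenever $S$ is Weierstrass over $k$. The converse uses general choices, and we obtain it only after a finite extension.
\end{remark}

\end{document}
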